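\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand\R{\mathbb{R}}
\newcommand\T{\mathbb{T}}
\newcommand\eps{\varepsilon}
\newcommand\dv{\operatorname{div}}
\newcommand\sgn{\operatorname{sgn}}

\begin{document}

\title[Blowup for penalised Navier-Stokes]{Finite time blowup for the penalised Navier-Stokes equations in four and higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The penalised Navier-Stokes equations $\partial_t u=\Delta u+\kappa\nabla\dv u+B_\theta(u,u)$ are local parabolic systems with the scaling, the Euclidean symmetries and the energy identity of the Navier-Stokes equations, to which they formally reduce as $\kappa\to\infty$. The value $\theta=\frac12$ is Temam's approximation, and $\theta>\frac12$ is the model of Plech\'a\v{c} and \v{S}ver\'ak, who found numerical evidence of blowup in dimensions $n\geq5$. We prove that blowup occurs in all these dimensions, for every $\theta\neq0$ and $\kappa>-1$. We also construct blowup in dimension four, where radial solutions are regular, for every $\theta$ slightly below $\frac12$ and every large $\kappa$. These solutions depend on three space variables, are nearly incompressible, and converge to a self-similar profile of Leray type. All data are smooth and compactly supported, and there is no force. We do not obtain blowup for the unforced Navier-Stokes equations themselves.
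\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of main results}

Tao \cite{tao} showed that the energy identity and the standard estimates on the nonlinearity cannot prevent blowup in the three-dimensional Navier-Stokes equations, by constructing an averaged nonlinearity for which they fail to do so. Related models were studied in \cite{coic,model,palasek}. Blowup for the true equations with a smooth external force has since been announced by OpenAI \cite{openai}; see also \cite{leiren}. To our knowledge the unforced problem is open on $\R^n$ for every $n\geq3$.

The operator in \cite{tao} is nonlocal, does not commute with translations or rotations, and is engineered to produce a prescribed cascade. In this paper we ask what happens when this freedom is removed. The only constant coefficient, $O(n)$-equivariant vector expressions that are bilinear in $u$ and $\nabla u$ are the combinations
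$$a(u\cdot\nabla)u+b\nabla|u|^2+c(\dv u)u,$$
and such an expression is orthogonal to every test field $u$ precisely when $b=c-\frac a2$. If we normalise $a=1$, as in the Navier-Stokes equations, and take an isotropic dissipation, we arrive at the \emph{penalised Navier-Stokes equations}
\begin{equation}\label{pns}
\begin{split}
\partial_t u&=\Delta u+\kappa\nabla\dv u+B_\theta(u,u),\\
B_\theta(u,u)&:=-(u\cdot\nabla)u-(\theta-\tfrac12)\nabla|u|^2-\theta(\dv u)u,
\end{split}
\end{equation}
where $\theta\in\R$ and $\kappa>-1$. The field $u$ need not be divergence-free, but divergence is strongly damped when $\kappa$ is large.

These equations are invariant under $u\mapsto\lambda u(\lambda^2t,\lambda x)$. Since $u\cdot B_\theta(u,u)=-\theta\dv(|u|^2u)$, they obey a local energy identity, and in particular
\begin{equation}\label{energy}
\frac12\frac{d}{dt}\int|u|^2\,dx+\int\left(|\nabla u|^2+\kappa(\dv u)^2\right)dx=0.
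\end{equation}
On divergence-free fields, $B_\theta$ agrees with the Euler nonlinearity up to a gradient, so the formal limit $\kappa\to\infty$ is the Navier-Stokes system for every $\theta$; see \cite{temam,rusin} for convergence results. The value $\theta=\frac12$ is the approximation of Temam \cite{temam}. The values $\theta=0$ and $\theta=1$ correspond to the rotational and ``EMAC'' forms of the nonlinearity used in computation \cite{emac}.

Smooth compactly supported data give rise to a unique solution on a maximal interval $[0,T_*)$, and $\|u(t)\|_{L^\infty}$ is unbounded if $T_*$ is finite (see Section \ref{notation}). Plech\'a\v{c} and \v{S}ver\'ak \cite{ps} proposed \eqref{pns}, in a different normalisation and with $\theta>\frac12$, as a model for the regularity problem. They proved that radial compactly supported data do not lead to singularities when $n\leq4$, and gave numerical evidence that they can do so when $n\geq5$. We know of no earlier proof of the latter assertion.

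\begin{theorem}[Blowup in five and higher dimensions]\label{high}
Let $n\geq5$, $\theta\neq0$ and $\kappa>-1$. Let $h\in C^\infty_c((0,\infty))$ be non-negative and not identically zero. Then for all sufficiently large $A$, the solution of \eqref{pns} on $\R^n$ with initial data $-A\theta^{-1}h(|x|)x/|x|$ has $T_*<\infty$.
\end{theorem}

The hypothesis $\theta\neq0$ cannot simply be dropped, as $|u|$ obeys a maximum principle when $\theta=\kappa=0$.

It is remarked in \cite{tao} that the earlier models with an energy identity, this one included, show evidence of blowup only from dimension five onwards. Our main result is that \eqref{pns} blows up below this threshold, by a different mechanism.

\begin{theorem}[Blowup in four dimensions]\label{main}
There exists $\theta_0<\frac12$ with the following property. Let $\theta_0<\theta<\frac12$, and let $\kappa$ be sufficiently large depending on $\theta$. Then there is $u_0\in C^\infty_c(\R^3\times\T;\R^4)$, independent of the periodic variable $x_4$, whose solution to \eqref{pns} has $T_*=1$. Moreover, there is a smooth non-zero $U:\R^3\to\R^4$ such that
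\begin{equation}\label{conv}
\sqrt{1-t}\ u(t,\sqrt{1-t}\,y,x_4)\to U(y)
\end{equation}
uniformly as $t\to1$.
\end{theorem}

Most of the work lies in the construction of $U$.

\begin{theorem}[Self-similar profiles]\label{profile}
For $\theta,\kappa$ as in Theorem \ref{main}, there is a smooth $U:\R^3\to\R^4$ such that $(1-t)^{-1/2}U(x/\sqrt{1-t})$, with $x\in\R^3$, solves \eqref{pns} on $\R^3\times\T$ for $t<1$, and
\begin{equation}\label{decay}
|U(y)|+|\nabla U(y)|\lesssim_{\theta,\kappa}(1+|y|)^{-1/2}.
\end{equation}
It is nearly incompressible, in the sense that $\|\dv U\|_{L^\infty}\leq2$ while $\|\nabla U\|_{L^\infty}\gtrsim_\theta\kappa^{1/2}$.
\end{theorem}

\begin{remark}
Theorem \ref{main} can be read as a statement on $\R^3$. An $x_4$-independent field $u=(v,w)$, with $v\in\R^3$ and $w\in\R$, solves \eqref{pns} exactly when
\begin{equation}\label{vw}
\begin{split}
\partial_tv&=\Delta v+\kappa\nabla\dv v+B_\theta(v,v)+(\tfrac12-\theta)\nabla w^2,\\
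\partial_tw&=\Delta w-v\cdot\nabla w-\theta w\dv v.
\end{split}
\end{equation}
This is the three-dimensional penalised equation coupled to one advected scalar. It is local and isotropic, and its energy is supercritical by the same margin as in the three-dimensional Navier-Stokes problem.
\end{remark}

\subsection{Overview of proof}

For radial fields the nonlinearity is a conservation law with respect to the measure $r^{2(n-1)/3}\,dr$. A constant inward flux corresponds to $|u|\sim r^{-(n-1)/3}$, which is more singular than the critical rate $r^{-1}$ exactly when $n>4$. Theorem \ref{high} follows by testing the equation against a slight perturbation of this measure. This is Kaplan's method \cite{kaplan}, and the weight plays the role of the weighted sums in the dyadic blowup proofs of Katz and Pavlovi\'c \cite{kp} and Cheskidov \cite{ches}.

In three space variables a constant flux is too inefficient. Instead we store the energy in the shear component $w$, and use a much weaker radial flow $v$ to concentrate it. When $\kappa$ is large, the first equation in \eqref{vw} reduces to
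$$(1+\kappa)\dv v\approx-(\tfrac12-\theta)w^2.$$
For $0<\theta<\frac12$ the fluid therefore contracts where $w$ is large, and this contraction amplifies $w$. The limiting system resembles the aggregation models of \cite{bcksv}.

That system has an explicit blowup solution, of infinite energy, in which $w$ is constant in space. At $\theta=\frac12$ its linearisation in similarity variables has a neutral mode, which is a polynomial of degree six. We show by shooting that decaying profiles branch off from this mode. An explicit Gaussian integral shows that they lie on the side $\theta<\frac12$, which is the side on which they correspond to real $w$. Shooting from a constant profile is a classical device for semilinear heat equations \cite{troy,buddqi}. A second shooting parameter, and an exit argument in the style of Wa\.zewski, handle finite $\kappa$.

Finally we truncate the profile and correct finitely many unstable modes. This is a standard procedure (see for instance \cite{crs,lizhou}), and it requires no knowledge of the unstable spectrum.

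\subsection{What about the true Navier-Stokes equations?}

Our results fall short of the unforced Navier-Stokes problem. The amplitude of $U$ grows like $\kappa^{1/2}$, so one cannot pass to the incompressible limit. For the true equations on $\R^3$, self-similar profiles with the decay \eqref{decay} are excluded by \cite{nrs,tsai}, using a maximum principle for the head pressure. Theorem \ref{profile} shows that a conclusion of that type does not follow from locality, isotropy, scaling and the local energy identity alone. We also leave open whether \eqref{pns} can blow up on $\R^3$ without the scalar $w$, and whether it can do so in dimension four when $\theta\geq\frac12$.

\section{Notation}\label{notation}

We write $X\lesssim Y$ if $|X|\leq CY$ for a constant $C$, and indicate its dependence on parameters by subscripts or in the text. We set $\T:=\R/\mathbb Z$.

Let $\mathcal A:=\Delta+\kappa\nabla\dv$. If $\mathbb P$ is the Leray projection, then
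\begin{equation}\label{lame}
e^{t\mathcal A}=\mathbb Pe^{t\Delta}+(1-\mathbb P)e^{(1+\kappa)t\Delta}.
\end{equation}
A \emph{mild solution} of \eqref{pns} in a Banach space $X$ is a continuous $X$-valued function satisfying Duhamel's formula for this semigroup. For integers $k>\frac n2+1$, the Gagliardo-Nirenberg inequalities give
$$\|B_\theta(u,u)\|_{H^{k-1}}\lesssim_{\theta,k}\|u\|_{L^\infty}\|u\|_{H^k}.$$
The usual contraction and Gronwall arguments then show that data in $C^\infty_c$ have a unique maximal mild $H^k$ solution. It is smooth, its lifespan $T_*$ is independent of $k$, and it can be continued as long as $\|u(t)\|_{L^\infty}$ stays bounded. By uniqueness it inherits the Euclidean symmetries of the data. This is the solution meant in Theorems \ref{high} and \ref{main}.

\section{Blowup in five and higher dimensions}

We prove Theorem \ref{high}. Suppose that $T_*=\infty$. The solution is $O(n)$-equivariant, so we may write
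$$u(t,x)=-\frac{1+\kappa}{\theta}\,f\big((1+\kappa)t,|x|\big)\frac{x}{|x|}.$$
Put $p:=\frac23(n-1)\geq\frac83$. Then $f(0,\cdot)=Ah$, and \eqref{pns} becomes
\begin{equation}\label{radial}
\partial_tf-\partial_r\left(\partial_rf+\frac{n-1}{r}f\right)=3f\partial_rf+\frac{n-1}{r}f^2=\frac32r^{-p}\partial_r(r^pf^2).
\end{equation}
Define
$$g(r):=r^pe^{-\sqrt r},\qquad\omega(r):=\tfrac34r^{p-1/2}e^{-\sqrt r},\qquad I(t):=\int_0^\infty fg\,dr.$$
On compact time intervals $f$ and its derivatives are bounded, and $f$ vanishes at $r=0$. We may therefore integrate by parts without boundary terms to obtain
$$I'=\int_0^\infty f^2\omega\,dr+\int_0^\infty f\tilde g\,dr,\qquad\tilde g:=g''-\frac{n-1}{r}g'.$$
We have $|\tilde g|\lesssim_nr^{p-2}(1+r)e^{-\sqrt r}$. Since $p-\frac72\geq-\frac56$, both
$$C_1:=\int_0^\infty\frac{\tilde g^2}{\omega}\,dr\qquad\text{and}\qquad C_2:=\int_0^\infty\frac{g^2}{\omega}\,dr$$
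are finite. Two applications of the Cauchy-Schwarz inequality give
$$I'\geq\frac12\int_0^\infty f^2\omega\,dr-\frac{C_1}2\geq\frac{I^2}{2C_2}-\frac{C_1}2.$$
For large $A$ we have $I(0)>\sqrt{2C_1C_2}$. Then $I'\geq I^2/(4C_2)$ for all time, so $I$ becomes infinite in finite time. This contradiction proves Theorem \ref{high}.

\section{Reduction to an ODE}

Let $0<\theta<\frac12$ and put $\eps:=1/(1+\kappa)$. For a radial field $v$ we have $\Delta v=\nabla\dv v$ and $(v\cdot\nabla)v=\frac12\nabla|v|^2$. The first equation in \eqref{vw} thus reads
\begin{equation}\label{v-radial}
\partial_tv+\theta\nabla|v|^2+\theta v\dv v=\nabla\left((1+\kappa)\dv v+(\tfrac12-\theta)w^2\right).
\end{equation}
We look for a profile of the form
\begin{equation}\label{ansatz}
U(y)=\left(Y(r)y,\ \Big(\frac{1+\kappa}{\frac12-\theta}\Big)^{1/2}W(r)\right),\qquad r=|y|,
\end{equation}
and introduce $Q:=\dv U+W^2$. On self-similar fields $\partial_t$ acts as $\frac12(1+r\partial_r)$, up to a power of $1-t$. Hence \eqref{vw} is equivalent to
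\begin{align}
W''+\frac2rW'&=r\left(\tfrac12+Y\right)W'+\left(\tfrac12-\theta W^2+\theta Q\right)W,\label{w-eq}\\
rY'&=Q-W^2-3Y,\label{y-eq}\\
Q'&=\eps rF,\label{q-eq}
\end{align}
where
\begin{equation}\label{f-def}
F:=\tfrac12(Q-W^2-Y)+\theta Y(3Q-3W^2-4Y).
\end{equation}
This system also makes sense when $\eps=0$ or $\theta\geq\frac12$, and we will use these values too.

We prescribe
\begin{equation}\label{data}
W(0)=(2\theta)^{-1/2}(1+\eta),\qquad W'(0)=0,\qquad Q(0)=q,
\end{equation}
and solve \eqref{y-eq} by
\begin{equation}\label{y-int}
Y(r)=\int_0^1(Q-W^2)(rs)\,s^2\,ds.
\end{equation}
Write \eqref{w-eq} as $W'(r)=r\int_0^1G(rs)s^2\,ds$, with $G$ its right-hand side, and integrate $W'$ and $Q'$ from the origin. Each of these three formulae gains a factor of $r$. The contraction mapping theorem, applied to bounded holomorphic functions on a small disc, therefore gives a unique solution near $r=0$, with $W,Y,Q$ even. We extend it to its maximal interval of existence. On compact subsets of that interval it depends smoothly on $(\theta,\eta,q,\eps)$. Evenness ensures that \eqref{ansatz} is smooth at the origin.

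Our task is now to choose $(\eta,q)$ so that the solution is global and decays.

\section{Construction of the profile}

In the first three steps we take $\eps=q=0$, so that $Q\equiv0$.

\subsection{First step: linearising at the constant solution}

Put
$$\sigma:=\frac12-\frac1{6\theta},\qquad\mu:=1-6\sigma=\frac1\theta-2.$$
We use $\mu$ as a parameter in place of $\theta$. Thus $\mu=0$ corresponds to $\theta=\frac12$, and $\mu>0$ to $\theta<\frac12$.

When $\eta=0$ the solution is $W\equiv(2\theta)^{-1/2}$, $Y\equiv-\frac1{6\theta}$. In general, write $W=(2\theta)^{-1/2}(1+z)$. Then $z(0)=\eta$, and
\begin{equation}\label{z-eq}
z''+\left(\frac2r-\sigma r\right)z'+z=rY_1z'-\frac32z^2-\frac12z^3,
\end{equation}
where
$$Y_1(r):=Y(r)+\frac1{6\theta}=-\frac1{2\theta}\int_0^1(2z+z^2)(rs)\,s^2\,ds.$$
As $\eta\to0$ we have $z/\eta\to\phi_\mu$ in $C^1$ on compact intervals, uniformly for small $\mu$. Here $\phi_\mu=\sum_{k\geq0}a_kr^{2k}$ is the regular solution of the linearised equation, given by
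\begin{equation}\label{rec}
a_0=1,\qquad(2k+2)(2k+3)a_{k+1}=(2k\sigma-1)a_k.
\end{equation}
For small $\mu$ we have $a_3<0$, and every $a_k$ with $k\geq4$ has the sign of $\mu$. At $\mu=0$ the series terminates:
\begin{equation}\label{hermite}
\phi_0(r)=-\tfrac1{105}H(r^2/6),\qquad H(\xi):=\xi^3-21\xi^2+105\xi-105.
\end{equation}

Fix $r_0\geq20$ so large that, for all small $\mu$, the polynomial $\sum_{k\leq3}a_kr^{2k}$ and its derivative are negative on $[r_0,\infty)$. If $\delta_0>0$ is small enough, then for all parameters in
$$\mathcal P:=\{(\mu,\eta):|\mu|<\delta_0,\ 0<\eta<\delta_0\}$$
the solution exists on $[0,r_0]$ and satisfies
\begin{equation}\label{inner}
W>0,\quad W^2<\tfrac98,\quad|z|+|z'|\lesssim\eta\quad\text{on }[0,r_0];\qquad z(r_0)<0,\quad z'(r_0)<0.
\end{equation}

\subsection{Second step: an exit trichotomy}

Let $(\mu,\eta)\in\mathcal P$, and follow the solution beyond $r_0$ for as long as
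\begin{equation}\label{mono}
W>0>W'.
\end{equation}
In this range $-1<z<0$, and $-\frac38\leq Y\leq0$ by \eqref{y-int} and \eqref{inner}. As \eqref{w-eq} is linear in $W'$, the solution cannot blow up there. By uniqueness $W$ and $W'$ cannot vanish together. So exactly one of the following happens:
\begin{itemize}
\item (Upward exit) At a finite radius, $W'=0<W$.
\item (Downward exit) At a finite radius, $W=0>W'$.
\item (Trapping) The inequalities \eqref{mono} hold for all $r\geq r_0$.
\end{itemize}
At an upward exit $W''=(\frac12-\theta W^2)W>0$. Both exits are therefore transversal, and each occurs for an open set of parameters.

\begin{lemma}[Steep solutions exit downward]\label{steep}
Let $m:=rz'/z$. If $m\geq16$ at some $r\geq r_0$ before the exit, then the solution exits downward. Consequently, every trapped solution obeys
\begin{equation}\label{poly}
|z(r)|+|z'(r)|\lesssim\eta(1+r)^{16}\qquad\text{for all }r\geq0,
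\end{equation}
uniformly in $\mathcal P$.
\end{lemma}

\begin{proof}
From \eqref{z-eq} we compute
$$rm'=r^2\left((\tfrac12+Y)m-\tfrac12(1+z)(2+z)\right)-m-m^2.$$
Here $\frac12+Y\geq\frac18$ and $\frac12(1+z)(2+z)\leq1$. When $m=16$ the right-hand side is thus at least $r^2-272>0$, so the inequality $m\geq16$ persists. It prevents $z'$ from vanishing, and it forces $|z|$ to grow at least like $r^{16}$ until $z=-1$. This is a downward exit. For a trapped solution we must then have $0<m<16$ on $[r_0,\infty)$, and \eqref{poly} follows from \eqref{inner}.
\end{proof}

\begin{lemma}[Exits in the linear regime]\label{linear}
Fix $0<|\mu|<\delta_0$. For all sufficiently small $\eta>0$, the exit is upward if $\mu>0$ and downward if $\mu<0$.
\end{lemma}

\begin{proof}
If $\mu>0$, then \eqref{rec} shows that $\phi_\mu'(R)>0$ for some $R>r_0$. For small $\eta$ we then have $W>0$ on $[0,R]$ and $W'(R)>0$, so the exit is upward.

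If $\mu<0$, then $\phi_\mu$ and $\phi'_\mu$ are negative on $[r_0,\infty)$, and $|\phi_\mu|$ grows faster than any polynomial. Hence $R\phi_\mu'(R)/\phi_\mu(R)>16$ for some $R>r_0$. For small $\eta$, \eqref{mono} holds on $[r_0,R]$ and $m(R)>16$, so Lemma \ref{steep} applies.
\end{proof}

\subsection{Third step: locating the trapped solutions}

\begin{lemma}[Direction of bifurcation]\label{direction}
If $\delta_0$ is small enough, then every trapped solution has $70\eta<\mu<90\eta$.
\end{lemma}

\begin{proof}
It suffices to show that $\mu/\eta\to8352/105=79.5\dots$ along any sequence of trapped solutions with $(\mu,\eta)\to(0,0)$.

The operator $\partial_r^2+(\frac2r-\sigma r)\partial_r$ is symmetric with respect to $d\gamma:=r^2e^{-\sigma r^2/2}\,dr$, and it has $H(\sigma r^2)$ as an eigenfunction with eigenvalue $-6\sigma$. We integrate \eqref{z-eq} against this eigenfunction. The boundary terms vanish by \eqref{poly}, and we obtain
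\begin{equation}\label{solv}
\mu\int_0^\infty z\,H(\sigma r^2)\,d\gamma=\int_0^\infty\left(rY_1z'-\tfrac32z^2-\tfrac12z^3\right)H(\sigma r^2)\,d\gamma.
\end{equation}
Put $\xi=r^2/6$ and
$$\bar H(\xi):=\int_0^1H(\xi s^2)s^2\,ds=\tfrac19\xi^3-3\xi^2+21\xi-35.$$
By \eqref{hermite} we have the pointwise limits
$$\frac z\eta\to-\frac{H}{105},\qquad\frac{rz'}\eta\to-\frac{2\xi H'}{105},\qquad\frac{Y_1}\eta\to\frac{2\bar H}{105}.$$
Divide \eqref{solv} by $\eta^2$. By \eqref{poly} we may use dominated convergence, which gives
\begin{equation}\label{ratio}
\frac\mu\eta\to\frac{\big\langle(4\xi\bar HH'+\frac32H^2)H\big\rangle}{105\,\langle H^2\rangle},
\end{equation}
where $\langle\cdot\rangle$ is the average with respect to $r^2e^{-r^2/12}\,dr$.

The moments are $\langle\xi^k\rangle=(2k+1)!!$, and hence
$$\langle\xi^kH\rangle=8k(k-1)(k-2)\,(2k+1)!!.$$
Thus $\langle\xi^kH\rangle/\langle H^2\rangle$ vanishes for $k\leq2$, and equals $1$, $36$, $990$, $25740$ for $k=3,4,5,6$. Modulo polynomials of degree two we have
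\begin{align*}
\xi\bar HH'&=\tfrac13\xi^6-\tfrac{41}3\xi^5+\tfrac{602}3\xi^4-1302\xi^3,\\
H^2&=\xi^6-42\xi^5+651\xi^4-4620\xi^3.
\end{align*}
Therefore
\begin{align*}
\langle\xi\bar HH'H\rangle/\langle H^2\rangle&=8580-13530+7224-1302=972,\\
\langle H^3\rangle/\langle H^2\rangle&=25740-41580+23436-4620=2976.
\end{align*}
The limit in \eqref{ratio} is $(3888+4464)/105=8352/105$, as claimed.
\end{proof}

We now fix $\delta_0$, and set $\theta_0:=1/(2+\delta_0)$.

\begin{proposition}[Opposite exits]\label{opposite}
Let $\theta_0<\theta<\frac12$. Then the exit is upward for $\eta_1:=\mu/90$ and downward for $\eta_2:=\mu/70$.
\end{proposition}

\begin{proof}
The sets $\mathcal P\cap\{\mu\geq90\eta\}$ and $\mathcal P\cap\{\mu\leq70\eta\}$ are convex, and by Lemma \ref{direction} they contain no trapped solutions. As both exits are open conditions, the type of exit is constant on each set. By Lemma \ref{linear} it is upward on the first and downward on the second.
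\end{proof}

\subsection{Fourth step: restoring the parameters $q$ and $\eps$}

Fix $\theta\in(\theta_0,\frac12)$. By \eqref{inner} and compactness there is $0<c<1$ such that $\frac12-\theta W(r_0)^2\geq4c$ whenever $\eta_1\leq\eta\leq\eta_2$ and $\eps=q=0$.

By continuity and transversality we may then choose $0<\delta<\min(c,10^{-2})$ and $R_0>r_0$ so that the following statements hold for all sufficiently small $\eps\geq0$ and all
$$(\eta,q)\in\mathcal R:=[\eta_1,\eta_2]\times[-2\delta,2\delta].$$
\begin{itemize}
\item[(i)] The solution exists on $[0,r_0]$, with $W>0$ and $W^2<\frac98$ there. Also $W'(r_0)<0$ and $\frac12-\theta W(r_0)^2>3c$.
\item[(ii)] If $\eta=\eta_1$, the solution leaves the region \eqref{mono} upward before radius $R_0$. If $\eta=\eta_2$, it leaves downward before radius $R_0$.
\end{itemize}

Let $r_1>R_0+1$ be a radius to be chosen shortly, independently of $\eps$, and assume that $5\eps r_1^2\leq\delta/100$. Consider the solution on $[0,r_1]$, stopped if it leaves \eqref{mono} after $r_0$. We have $W^2\leq\frac98$ on this range. As long as $|Q|\leq3\delta$, \eqref{y-int} and \eqref{f-def} give $|Y|\leq\frac12$ and $|F|\leq10$. By \eqref{q-eq} and a continuity argument, the solution exists on the whole range and obeys
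\begin{equation}\label{mid}
|Q-q|\leq\delta/100,\qquad|Y|\leq\tfrac12.
\end{equation}
For $r\geq r_0$ it also obeys
\begin{equation}\label{pot}
\tfrac12-\theta W^2+\theta Q\geq c.
\end{equation}
In particular, all exits from \eqref{mono} in $[r_0,r_1]$ are transversal.

\begin{lemma}[Decay before exit]\label{slow}
If \eqref{mono} holds on $[r_0,r_1)$, then $W(r)\leq2(r/r_0)^{-c/4}$ for $r_0\leq r\leq r_1-1$.
\end{lemma}

\begin{proof}
The negative quantity $\ell:=W'/W$ satisfies
$$\ell'=\left(r(\tfrac12+Y)-\tfrac2r\right)\ell+\left(\tfrac12-\theta W^2+\theta Q\right)-\ell^2\geq r\ell+c-\ell^2,$$
by \eqref{w-eq}, \eqref{mid} and \eqref{pot}. Suppose that $\ell(R)>-c/(4R)$ for some $R\in[r_0,r_1-1]$. Whenever $R\leq r<R+1$ and $\ell(r)\geq-c/(4R)$, the last display gives $\ell'(r)\geq c/2$. So $\ell$ reaches zero before $R+1$, which is absurd. Hence $\ell\leq-c/(4r)$ on $[r_0,r_1-1]$, and we integrate.
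\end{proof}

By this lemma and the monotonicity of $W$, we can fix $r_1$ so large that, for every solution obeying \eqref{mono} on $[r_0,r_1)$, both $W(r_1)^2$ and $\int_0^1W(r_1s)^2s^2\,ds$ are at most $\delta/100$. For such solutions, \eqref{y-int} and \eqref{mid} yield
\begin{equation}\label{entry}
W(r_1)^2\leq\frac\delta{100},\qquad\left|Y(r_1)-\frac{Q(r_1)}3\right|\leq\frac\delta{50}.
\end{equation}
From now on $\eps>0$ is any number small enough for the requirements of this step. This is the largeness condition on $\kappa$.

\subsection{Fifth step: the far field}

Put $Z:=W+rW'$ and $\rho(r):=\delta(r/r_1)^{-3/2}$. For $r\geq r_1$ we replace \eqref{mono} by the more restrictive conditions
\begin{equation}\label{block}
|Z|\leq W/4,\qquad|Q|\leq\rho.
\end{equation}

\begin{lemma}[Far field exits are transversal]\label{far}
Suppose that \eqref{mono} holds on $[r_0,r_1)$ and \eqref{block} holds on $[r_1,R]$, where $R\geq r_1$. Then on $[r_1,R]$ we have
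\begin{equation}\label{far-bounds}
W>0,\qquad W^2\leq\rho/100,\qquad|Y|\leq3\rho/4.
\end{equation}
If one of the inequalities \eqref{block} is an equality at $R$, then it fails for all $r$ slightly larger than $R$.
\end{lemma}

\begin{proof}
The first condition in \eqref{block} says that $-\frac54W\leq rW'\leq-\frac34W$. As $W$ and $W'$ cannot vanish together, $W$ is positive. The bound on $W^2$ follows by integration from \eqref{entry}.

Next, \eqref{entry} gives $|Y(r_1)|<3\delta/4$. At any point where $|Y|=3\rho/4$, equation \eqref{y-eq} gives
$$r|Y|'\leq\left(1+\tfrac1{100}-\tfrac94\right)\rho<-\tfrac98\rho=r(3\rho/4)'.$$
This proves \eqref{far-bounds}.

If $|Q|=\rho$, then since $\rho\leq10^{-2}$ we see from \eqref{f-def} that
$$F\sgn Q\geq\tfrac12\left(1-\tfrac1{100}-\tfrac34\right)\rho-3\rho^2>0.$$
Hence $|Q|'>0>\rho'$.

Finally, by \eqref{w-eq} the ratio $\zeta:=Z/W$ satisfies
$$\zeta'=r\left(\tfrac12\zeta+Y(\zeta-1)+\theta(Q-W^2)\right)-\frac{\zeta(\zeta-1)}r.$$
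If $|\zeta|=\frac14$, then $|\zeta|'\geq r(\frac18-2\rho)-\frac1r>0$.
\end{proof}

\subsection{Sixth step: shooting in two parameters}

For $(\eta,q)\in\mathcal R$, let $R=R(\eta,q)$ be the first radius $r\geq r_0$ at which one of the following holds:
\begin{itemize}
\item $W\leq0$ or $W'\geq0$;
\item $r\geq r_1$, and either $|Z|\geq W/4$ or $|Q|\geq\rho$.
\end{itemize}
If there is no such radius, set $R=\infty$. The bounds in the last two steps show that the solution cannot blow up before or at a finite $R$, and that it is global if $R=\infty$.

Suppose for contradiction that $R$ is finite throughout $\mathcal R$. We claim that $R$ is continuous. It is lower semicontinuous, because the listed conditions are closed. For upper semicontinuity it is enough that one of the listed inequalities holds strictly at radii slightly larger than $R$. When $R<r_1$, this is the transversality from the fourth step. When $R\geq r_1$, either \eqref{block} already fails at $R=r_1$, or Lemma \ref{far} applies. This proves the claim.

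The map $(\eta,q)\mapsto(Z(R),Q(R))$ is therefore continuous on $\mathcal R$. It never vanishes. Indeed, $Z=W>0$ at an upward exit, $Z=rW'<0$ at a downward exit, and in the remaining cases $|Z|\geq W/4>0$ or $|Q|\geq\rho>0$.

On the other hand, (ii) shows that $Z(R)>0$ on the side $\eta=\eta_1$, and that $Z(R)<0$ on the side $\eta=\eta_2$. On the sides $q=\pm2\delta$, \eqref{mid} shows that $R\leq r_1$ and $\pm Q(R)>0$. By the Poincar\'e-Miranda theorem the map has a zero, which is a contradiction.

Thus $R=\infty$ for some $(\eta,q)\in\mathcal R$. For this solution, \eqref{block}, \eqref{far-bounds} and \eqref{y-eq} give
$$|W|+r|W'|\lesssim_\theta r^{-3/4},\qquad|Y|+r|Y'|\lesssim_\theta r^{-3/2}$$
for $r\geq r_1$. The field \eqref{ansatz} therefore obeys \eqref{decay}. Also $|\dv U|=|Q-W^2|\leq2$ everywhere. Finally, $W(0)\geq1$ and $W(r_1)\leq10^{-2}$, with $r_1$ independent of $\kappa$, so $\|\nabla U\|_{L^\infty}\gtrsim_\theta\kappa^{1/2}$. This proves Theorem \ref{profile}.

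\section{From the profile to compactly supported data}

We now prove Theorem \ref{main}. We regard $x_4$-independent fields as maps from $\R^3$ to $\R^4$, and allow implied constants to depend on $\theta$, $\kappa$ and $U$. Let $B$ be the symmetric bilinear form associated to $B_\theta$, and let
$$X:=W^{1,12}(\R^3;\R^4)\subset L^\infty.$$
Then $B$ is bounded from $X\times X$ to $L^{12}$, and $U\in X$ by \eqref{decay}. By \eqref{lame} and the boundedness of $\mathbb P$ on $L^{12}$, the equation \eqref{pns} is locally well-posed in $X$. The self-similar solution is continuous in time with values in $X$, so it is a mild solution, by uniqueness for the linear equation in $L^{12}$.

\subsection{First step: similarity variables}

Write
\begin{equation}\label{sim}
u(t,x)=\frac1{\sqrt{1-t}}\big(U+f(s)\big)\left(\frac x{\sqrt{1-t}}\right),\qquad s:=-\log(1-t).
\end{equation}
Then $u$ is a mild solution in $X$ if and only if
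\begin{equation}\label{duh}
f(s)=S_0(s)f(0)+\int_0^sS_0(s-s')\big(2B(U,f)+B(f,f)\big)(s')\,ds',
\end{equation}
where
$$S_0(s)g(y):=e^{-s/2}\big(e^{(1-e^{-s})\mathcal A}g\big)(e^{-s/2}y).$$
This semigroup is strongly continuous on $X$. Since $\frac12-\frac3{24}=\frac38$, it obeys
\begin{equation}\label{s0}
\|S_0(s)\|_{X\to X}\lesssim e^{-3s/8},\qquad\|S_0(s)\|_{L^{12}\to X}\lesssim(1+s^{-1/2})e^{-3s/8}.
\end{equation}
Fix $s_0$ with $\|S_0(s_0)\|_{X\to X}\leq\frac12$. Let $S(s)$ be the solution operator of \eqref{duh} with the term $B(f,f)$ deleted, and put $S:=S(s_0)$.

By \eqref{s0} and the singular Gronwall inequality, for small $f(0)\in X$ the solution of \eqref{duh} exists on $[0,s_0]$ and satisfies
\begin{equation}\label{step}
\sup_{0\leq s\leq s_0}\|f(s)\|_X\lesssim\|f(0)\|_X,\qquad f(s_0)=Sf(0)+N(f(0)).
\end{equation}
Here $N(0)=0$, and for small $g,g'$ we have
\begin{equation}\label{quad}
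\|N(g)-N(g')\|_X\lesssim(\|g\|_X+\|g'\|_X)\|g-g'\|_X.
\end{equation}

\subsection{Second step: finitely many unstable modes}

\begin{lemma}
The operator $S-S_0(s_0)$ is compact on $X$.
\end{lemma}

\begin{proof}
As $X$ is reflexive, it suffices to show that if $g_j\to0$ weakly in $X$, then
$$(S-S_0(s_0))g_j=2\int_0^{s_0}S_0(s_0-s)B(U,S(s)g_j)\,ds$$
tends to zero in norm. By \eqref{s0} and dominated convergence, we need only treat the integrand for each fixed $s<s_0$.

The functions $B(U,S(s)g_j)$ tend to zero weakly in $L^{12}$. By \eqref{decay}, their $L^{12}$ norms outside a large ball are uniformly small. Consider their restrictions to a fixed ball, convolved with a heat kernel or its gradient. These convolutions tend to zero pointwise and are dominated by a fixed rapidly decreasing function, so they tend to zero in $L^{12}$. The claim now follows from \eqref{lame}.
\end{proof}

By the analytic Fredholm theorem, the spectrum of $S$ outside the closed disc of radius $\frac12$ consists of isolated eigenvalues of finite algebraic multiplicity. Choose $\lambda\in(\frac12,1)$ so that the circle of radius $\lambda$ misses the spectrum. Let $\pi$ be the spectral projection for the exterior of this circle. It is real and has finite rank, and $S$ is invertible on its range. There are $\lambda_-<\lambda<\lambda_+$ such that
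\begin{equation}\label{dich}
\|S^k(1-\pi)\|\lesssim\lambda_-^k,\qquad\|S^{-k}\pi\|\lesssim\lambda_+^{-k}\qquad(k\geq0).
\end{equation}

\subsection{Third step: choosing the data}

Since $C^\infty_c$ is dense in $X$ and $\pi X$ is finite-dimensional, there is a linear map $E:\pi X\to C^\infty_c$ with $\pi E$ equal to the identity. Choose $g\in C_c^\infty$ such that $h:=g-U$ is sufficiently small in $X$. We look for a sequence $(f_k)_{k\geq0}$ in $X$ satisfying
\begin{equation}\label{lp}
\begin{split}
f_k={}&S^k(1-\pi)\big(h+E(b-\pi h)\big)\\
&+\sum_{0\leq j<k}S^{k-1-j}(1-\pi)N(f_j)-\sum_{j\geq k}S^{k-1-j}\pi N(f_j),
\end{split}
\end{equation}
where
$$b:=-\sum_{j\geq0}S^{-1-j}\pi N(f_j).$$
Use the norm $\sup_k\lambda^{-k}\|f_k\|_X$. By \eqref{quad} and \eqref{dich}, on a ball of small radius $\alpha$ the right-hand side of \eqref{lp} has norm $\lesssim\|h\|_X+\alpha^2$ and Lipschitz constant $\lesssim\alpha$. Taking first $\alpha$ and then $\|h\|_X$ small, we obtain a fixed point.

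From \eqref{lp} we have $f_{k+1}=Sf_k+N(f_k)$ and $\pi f_0=b$. As $\pi(h+E(b-\pi h))=b$ as well, it follows that $f_0=h+E(b-\pi h)$. Hence
$$u_0:=U+f_0=g+E(b-\pi h)\in C^\infty_c.$$
By \eqref{step}, the solution of \eqref{duh} with $f(0)=f_0$ is global, satisfies $f(ks_0)=f_k$, and tends to zero in $X$. Thus \eqref{sim} defines a mild solution $u$ in $X$ on $[0,1)$ which obeys \eqref{conv}.

Since $H^3(\R^3)\subset W^{1,12}(\R^3)$, uniqueness in $X$ identifies $u$ with the solution of Section \ref{notation} while both exist. It is bounded on compact subintervals of $[0,1)$, so $T_*\geq1$. By \eqref{conv} we have $\sqrt{1-t}\,\|u(t)\|_{L^\infty}\to\|U\|_{L^\infty}>0$, so $T_*=1$. This proves Theorem \ref{main}.

\begin{thebibliography}{99}

\bibitem{bcksv} M. P. Brenner, P. Constantin, L. P. Kadanoff, A. Schenkel, S. C. Venkataramani, \emph{Diffusion, attraction and collapse}, Nonlinearity \textbf{12} (1999), 1071--1098.

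\bibitem{buddqi} C. J. Budd, Y.-W. Qi, \emph{The existence of bounded solutions of a semilinear elliptic equation}, J. Differential Equations \textbf{82} (1989), 207--218.

\bibitem{emac} S. Charnyi, T. Heister, M. A. Olshanskii, L. G. Rebholz, \emph{On conservation laws of Navier-Stokes Galerkin discretizations}, J. Comput. Phys. \textbf{337} (2017), 289--308.

\bibitem{ches} A. Cheskidov, \emph{Blow-up in finite time for the dyadic model of the Navier-Stokes equations}, Trans. Amer. Math. Soc. \textbf{360} (2008), 5101--5120.

\bibitem{coic} M. P. Coiculescu, \emph{Partial regularity and blowup for an averaged three-dimensional Navier-Stokes equation}, arXiv:2307.15986.

\bibitem{crs} C. Collot, P. Rapha\"el, J. Szeftel, \emph{On the stability of type I blow up for the energy super critical heat equation}, Mem. Amer. Math. Soc. \textbf{260} (2019).

\bibitem{model} \emph{Finite time blow up for a model of incompressible Navier-Stokes equations}, arXiv:1811.09394.

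\bibitem{kaplan} S. Kaplan, \emph{On the growth of solutions of quasi-linear parabolic equations}, Comm. Pure Appl. Math. \textbf{16} (1963), 305--330.

\bibitem{kp} N. H. Katz, N. Pavlovi\'c, \emph{Finite time blow-up for a dyadic model of the Euler equations}, Trans. Amer. Math. Soc. \textbf{357} (2005), 695--708.

\bibitem{leiren} Z. Lei, X. Ren, \emph{A simplified proof of finite-time blowup of Navier-Stokes with smooth forcing}, arXiv:2611.41379.

\bibitem{lizhou} Z. Li, T. Zhou, \emph{Finite-time blowup for Keller-Segel-Navier-Stokes system in three dimensions}, arXiv:2404.17228.

\bibitem{nrs} J. Ne\v{c}as, M. R\r{u}\v{z}i\v{c}ka, V. \v{S}ver\'ak, \emph{On Leray's self-similar solutions of the Navier-Stokes equations}, Acta Math. \textbf{176} (1996), 283--294.

\bibitem{openai} OpenAI, \emph{Finite time blowup for Navier-Stokes}, preprint, September 2026.

\bibitem{palasek} S. Palasek, \emph{Finite-time blow-up in an elementary model of the 3D Navier-Stokes equations}, arXiv:2605.13827.

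\bibitem{ps} P. Plech\'a\v{c}, V. \v{S}ver\'ak, \emph{Singular and regular solutions of a nonlinear parabolic system}, Nonlinearity \textbf{16} (2003), 2083--2097; arXiv:math/0302129.

\bibitem{rusin} W. Rusin, \emph{Incompressible 3D Navier-Stokes equations as a limit of a nonlinear parabolic system}, J. Math. Fluid Mech. \textbf{14} (2012), 383--405.

\bibitem{tao} T. Tao, \emph{Finite time blowup for an averaged three-dimensional Navier-Stokes equation}, J. Amer. Math. Soc. \textbf{29} (2016), 601--674.

\bibitem{temam} R. Temam, \emph{Une m\'ethode d'approximation de la solution des \'equations de Navier-Stokes}, Bull. Soc. Math. France \textbf{96} (1968), 115--152.

\bibitem{troy} W. C. Troy, \emph{The existence of bounded solutions of a semilinear heat equation}, SIAM J. Math. Anal. \textbf{18} (1987), 332--336.

\bibitem{tsai} T.-P. Tsai, \emph{On Leray's self-similar solutions of the Navier-Stokes equations satisfying local energy estimates}, Arch. Rational Mech. Anal. \textbf{143} (1998), 29--51.

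\end{thebibliography}

\end{document}
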